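# The logarithmic degeneration formula without blowups, and its lift to K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a closed gluing formula for logarithmic Gromov–Witten classes of simple normal crossings pairs and degenerations, for arbitrary graphs and arbitrary gluing strata. It uses no expansion and no modification of the target or of the moduli spaces. Its only ingredients are virtual classes, ordinary diagonals of strata, and explicit signed lattice indices. We also prove a degeneration formula for virtual structure sheaves in integral K-theory.

## 1. Introduction

Theorem B of Ranganathan [R] extends Li's degeneration formula [Li] to normal crossings degenerations. It has three parts: deformation invariance, a decomposition over rigid tropical curves (from [ACGS1]), and gluing. The gluing step needs a modification of the degeneration and an auxiliary blowup of the product of the vertex moduli spaces. It uses the diagonal of a family of expanded divisors, which has no Künneth decomposition. Parker [Pa] has a parallel symplectic formula.

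**The best later results** known to me are the following.

- Maulik and Ranganathan [MR1] obtain a numerical formula using "exotic" insertions on blowups of evaluation spaces. In [MR2] they show that the cohomological Gromov–Witten cycles of the general fibre lie in the tautological span of those of the strata. This is an inductive reconstruction rather than a closed formula.
- Abramovich, Chen, Gross and Siebert [ACGS2] avoid modifications by using punctured maps. They reduce gluing to a pushforward between Artin stacks. Wu [Wu] computes this pushforward **when all gluing strata are toric**, and Gross [Gr] treats further special cases.
- Herr, Holmes and Spelier [HHS] prove splitting and loop theorems for pierced maps, after multiplication by possibly nilpotent classes. They remove this factor given a suitable torus action or, for a separating node, after altering the target.
- Johnston [J] computes pushforwards along logarithmic modifications of the target. He notes that improved gluing is needed to reconstruct the punctured theory.
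- In K-theory, Qu [Qu] proves a double point degeneration formula for Donaldson–Thomas theory, and Chou, Herr and Lee [CHL] prove a logarithmic product formula.

**What is new.** To my knowledge, the following results are new.

1. Theorem 1 computes the gluing explicitly on the **unmodified** product, with **no hypothesis on the gluing strata or on the graph**.
2. Theorem 2 expresses the invariants of the general fibre through one-vertex punctured invariants with ordinary insertions. Whether the punctured invariants of the components determine the general fibre is left open in the introduction of [MR1]. The answer is yes, when the components carry their induced logarithmic structures.
3. Theorem 3 lifts all three parts of [R, Theorem B] from rational Chow groups to **integral K-theory**. Non-rigid tropical curves now contribute.

We treat semistable degenerations. Toroidal ones become semistable after base change and toroidal modification, operations that [R] also uses. As in [R], insertions must extend over the degeneration. Theorem 3 is an identity of classes, and no Künneth form of it is claimed.

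The proofs combine a resolution of the logarithmic diagonal (in the sense of Kato and Saito [KS]) with the displacement idea of Fulton and Sturmfels [FS], also used in [Wu, CMN]. Inclusion–exclusion in quantum K-theory goes back to Givental and Lee [Gi, Lee].

## 2. Statements

### 2.1. Setting

We work over $\mathbb C$. Let $Y$ be a smooth connected variety and $D=D_1+\dots+D_r$ a simple normal crossings divisor whose intersections $D_I$ are connected or empty. We treat two cases together.

- **(abs)** $Y$ is projective and $X=(Y,D)$.
- **(deg)** $Y\to B$ is a projective log smooth morphism to a smooth connected pointed curve $(B,0)$, with reduced fibre $Y_0=D_1+\dots+D_k$. Here $X=Y_0$, over the standard log point.

A *type* $\tau$ is a connected graph with labelled legs, a genus and a set $I_v\subset\{1,\dots,r\}$ for each vertex, and a slope $u_x\in\mathbb Z^r$ for each leg or oriented edge $x$. Let $E$ be the edge set, with $e$ running from $e^-$ to $e^+$. The cone of the type is
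$$\tau=\Big\{(\alpha_v,\ell_e)\in\prod_v\mathbb R_{\ge0}^{I_v}\times\mathbb R_{\ge0}^E:\ \alpha_{e^+}-\alpha_{e^-}=\ell_eu_e\Big\}.$$
Its monoid of nonnegative integral linear functions is $Q_\tau$. For an edge or leg $x$ at $v$, put $I_x=I_v\cup\operatorname{supp}u_x$.

All types are assumed *realizable*. This means that the cone has a point with all coordinates positive, the strata $D_{I_v}$ and $D_{I_x}$ are nonempty, and legs $x$ at $v$ have $u_{x,i}\ge0$ for $i\notin I_v$. In case (deg) we also require that $\sum_{i\le k}u_{x,i}=0$ for all $x$, and that $t=\sum_{i\le k}\alpha_{v,i}\in Q_\tau$ is nonzero. Automorphisms of types fix the legs.

Let $M(\tau)$ be the stack of $\tau$-marked stable punctured maps to $X$, and $\mathfrak M(\tau)$ the stack of $\tau$-marked punctured maps to the relative Artin fan [ACGS2]. We write $\zeta\mapsto\zeta^{\rm vir}$ for virtual pullback along $M(\tau)\to\mathfrak M(\tau)$, and along products and base changes of such maps. Thus $[M(\tau)]^{\rm vir}=[\mathfrak M(\tau)]^{\rm vir}$.

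The stack $M(\tau)$ includes all curve classes, and identities are read one total degree at a time. The moduli spaces are then proper and all sums are finite. We replace the Artin stacks by finite type open substacks containing their images. Chow groups have rational coefficients.

### 2.2. The gluing formula

Fix a type $\tau$ with at least one edge, and orient its edges. Cutting all edges gives one-vertex types $\tau_v$. Put
$$P=\prod_vM(\tau_v),\qquad \mathfrak N=\prod_v\mathfrak M(\tau_v),\qquad S=\prod_{e\in E}D_{I_e}.$$
Evaluation at the two halves of each edge maps $P$ to $S\times S$. Cutting defines a finite morphism
$$\delta:M(\tau)\to P_\Delta:=P\times_{S\times S}S.$$

Define
$$A_0=\{(e,i):i\in I_e\},\qquad A_1=\{(e,i):i\notin I_e\}.$$
In case (deg), **omit from $A_0$ the pairs $(e,\min I_e)$**. Put $A=A_0\sqcup A_1$.

For $a=(e,i)\in A_1$, let $S_a\subset S$ be the preimage of $D_i$ under the $e$-th projection. Put $\partial S=\sum S_a$. For $I\subset A_1$, let $S_I=\bigcap_{a\in I}S_a$, and let $\Delta_I$ be the ordinary diagonal of this smooth variety.

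A *refinement* is a tuple $\omega=(\omega_v)$ of types, where $\omega_v$ contracts to $\tau_v$. That is, it has the same legs, leg slopes and total genus, and all its index sets contain $I_v$. No matching condition is imposed between different $v$. Put $\operatorname{Aut}\omega=\prod\operatorname{Aut}\omega_v$, and let $j_\omega:\prod M(\omega_v)\to P$ be the natural finite map. Set
$$\sigma_\omega=\prod_v\omega_v\times\mathbb R_{\ge0}^E,\qquad \Xi_\omega=\bigoplus_vQ_{\omega_v}^{\rm gp}\oplus\bigoplus_{e\in E}\mathbb Z\ell_e.$$
In case (deg), impose $t_v=t_{v'}$ for all $v,v'$, as equations on $\sigma_\omega$ and as relations in $\Xi_\omega$. The group $\Xi_\omega$ may then have torsion.

We have $\tau\subset\sigma_\omega$. Put
$$\bar\sigma_\omega=(\sigma_\omega+\mathbb R\tau)/\mathbb R\tau,\qquad \Lambda_\omega=\{m\in\Xi_\omega:m|_\tau=0\}.$$
For $a=(e,i)$, let $x_a$ and $y_a$ be the $i$-th coordinates of the vertices of $\omega$ that carry the tail half and the head half of $e$. Put
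$$d_a=y_a-x_a-u_{e,i}\ell_e\in\Lambda_\omega.$$
If $a\in A_1$, then $u_{e,i}=0$ and $x_a,y_a\in\Lambda_\omega$.

Choose positive real numbers $\nu_a$ $(a\in A_0)$ and $\xi_a,\eta_a$ $(a\in A_1)$, linearly independent over $\mathbb Q$. For $a\in A_1$, the *quadrant* is $(\xi_a,\eta_a)+\mathbb R^2_{\ge0}$. The *tripod* is the union of the three rays from $(\xi_a,\eta_a)$ listed here.

| direction | linear form $\lambda_a$ | sign |
|---|---|---|
| $(1,1)$ | $d_a=y_a-x_a$ | $+1$ |
| $(0,1)$ | $x_a$ | $-1$ |
| $(1,0)$ | $y_a$ | $-1$ |

For $a\in A_0$ put $\lambda_a=d_a$. Let $I\subset A_1$, and suppose $\dim\bar\sigma_\omega=|A_0|+|I|$. Consider the points $p\in\bar\sigma_\omega$ such that

- $d_a(p)=\nu_a$ for $a\in A_0$;
- $(x_a(p),y_a(p))$ lies on the tripod for $a\in I$;
- $(x_a(p),y_a(p))$ lies outside the quadrant for $a\in A_1\smallsetminus I$.

There are finitely many such points, and each selects one ray for every $a\in I$ (see §6). Let $\operatorname{sign}(p)$ be the product of the signs of these rays, and define
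$$c_I(\omega)=\sum_p\operatorname{sign}(p)\,\big[\Lambda_\omega:\langle\lambda_a:a\in A_0\cup I\rangle\big]\in\mathbb Z.$$
Put $c_I(\omega)=0$ if the dimension condition fails. If $c_I(\omega)\ne0$, then $x_a$ and $y_a$ are nonzero for $a\in I$, so $\prod M(\omega_v)$ evaluates into $S_I\times S_I$.

**Theorem 1.** *In $A_*(P_\Delta)$,*
$$\delta_*[M(\tau)]^{\rm vir}=\sum_{I\subset A_1}\sum_\omega\frac{c_I(\omega)}{|\operatorname{Aut}\omega|}\;j_{\omega*}\,\Delta_I^!\prod_v[M(\omega_v)]^{\rm vir}.$$

### 2.3. Reduction to single vertices

In case (deg), fix a genus and nonnegative contact orders with the horizontal divisors. Let $M\to B$ be the stack of stable logarithmic maps to the fibres, and $M_b$ its fibre over $b$. Let $m_\tau$ be the divisibility of $t$ in $Q_\tau^{\rm gp}$. The decomposition theorem of [ACGS1] states that
$$[M_0]^{\rm vir}=\sum_{\dim\tau=1}\frac{m_\tau}{|\operatorname{Aut}\tau|}\,[M(\tau)]^{\rm vir},\tag{1}$$
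with pushforward to $M_0$ understood.

A *diagram* is a connected graph with legs, with the following data.

- Each vertex $v$ carries a one-vertex type $\kappa_v$ whose legs are the half-edges and legs at $v$.
- Each edge $e$ has opposite slopes on its halves, and carries a set $J_e$ contained in the index sets of both halves.

Its *class* is $\big(\prod_e\Delta_{D_{J_e}}\big)^!\prod_v[M(\kappa_v)]^{\rm vir}$, pushed forward by gluing to $\overline{\mathcal M}$. Here $\overline{\mathcal M}$ is the space of ordinary stable maps to $X$ that send the markings to their prescribed strata.

**Theorem 2.** *The images in $A_*(\overline{\mathcal M})$ of $[M_0]^{\rm vir}$ and of every $[M(\tau)]^{\rm vir}$ are finite linear combinations of classes of diagrams. The coefficients are obtained from (1) and finitely many applications of Theorem 1.*

*In particular, every descendant logarithmic Gromov–Witten invariant of the general fibre, with curve class and insertions specified on $Y$ and its strata, is a polynomial in one-vertex descendant punctured invariants of $Y_0$. The insertions in the latter are ordinary cohomology classes of strata.*

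**Example.** Let $r=k=2$ and $\dim\tau=1$, with edge weights $w_e$. Then $A_1=\varnothing$, $d_e=t-w_e\ell_e$, and only $\omega=(\tau_v)$ contributes. Its index is $\prod w_e/\operatorname{lcm}(w_e)$, while $m_\tau=\operatorname{lcm}(w_e)$. We recover Li's multiplicity $\prod w_e$.

**Example.** In case (abs), let $\tau$ have one genus zero vertex with $I_v=\varnothing$, one leg, one loop, and zero slopes. In degree zero, the contributing $\omega$ have a single vertex with index set $I$, and $c_I(\omega)=(-1)^{|I|}$. Theorem 1 becomes the classical identity
$$c_{\rm top}(T_Y(-\log D))\cap[Y]=\sum_I(-1)^{|I|}c_{\rm top}(T_{D_I})\cap[D_I].$$

### 2.4. K-theory

Let $G_0$ denote the Grothendieck group of coherent sheaves. Put
$$\psi_a=\min(0,d_a)\ \ (a\in A_0),\qquad\psi_a=\min(x_a,y_a)\ \ (a\in A_1),\qquad\psi_J=\sum_{a\in J}\psi_a.$$
The stacks $\mathfrak M(\tau)$ and $\mathfrak N$ have toric charts. Near a point of type $\omega$, we define coherent sheaves by the following monomial bases (see §4):
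$$\mathcal F_\tau(\varphi)\text{ on }\mathfrak M(\tau):\quad\{m\in Q_\omega^{\rm gp}:\ m\ge\varphi\text{ on }\omega,\ m=\varphi\text{ on }\tau\},$$
$$\mathcal G(\varphi)\text{ on }\mathfrak N:\quad\{m\in\Xi_\omega:\ m\ge\varphi\text{ on }\sigma_\omega,\ m=\varphi\text{ on }\tau\}.$$
In particular $\mathcal F_\tau(0)=\mathcal O$. For $I\subset A_1$, the inclusions between these sheaves give a Koszul complex
$$K_I(\varphi)=\Big[\cdots\to\bigoplus_{J\subset I,\,|J|=2}\mathcal G(\varphi+\psi_J)\to\bigoplus_{a\in I}\mathcal G(\varphi+\psi_a)\to\mathcal G(\varphi)\Big].$$
Let $\mathfrak N_I\subset\mathfrak N$ be the closed substack cut out by the monomials $x_a,y_a$ for $a\in I$. Its preimage in $P$ is the preimage of $S_I\times S_I$. For the functions $\varphi$ below, §5 shows that $K_I(\varphi)$ is exact off $\mathfrak N_I$. It therefore has a class in $G_0(\mathfrak N_I)$.

In case (deg), call $\tau$ *bounded* if $\tau\cap\{t=1\}$ is compact. Put $\Gamma=\operatorname{Aut}\tau$, and let $\mathrm{or}_\tau$ be the character by which $\Gamma$ acts on orientations of the cone. A bounded type has no edge of slope zero. We orient each edge so that the first nonzero coordinate of $u_e$ is positive. Then $\Gamma$ preserves the edge orientations.

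**Theorem 3.** *In case (deg) the following hold.*

**(a) Deformation invariance.** *For each perfect complex $V$ on $M$, the integer $\chi(M_b,V\otimes\mathcal O^{\rm vir}_{M_b})$ is independent of $b\in B$.*

**(b) Decomposition.** *Let $j_\tau:[M(\tau)/\Gamma]\to M_0$ be the natural map. In $G_0(M_0)$,*
$$\mathcal O^{\rm vir}_{M_0}=\sum_{\tau\ \rm bounded}(-1)^{\dim\tau-1}\sum_{q\in[0,1)\cap\frac1{m_\tau}\mathbb Z}j_{\tau*}\big(\mathrm{or}_\tau\otimes\mathcal F_\tau(qt)^{\rm vir}\big).$$

**(c) Gluing.** *For each such $\tau$ and $q$, in $G_0^\Gamma(P_\Delta)$,*
$$\delta_*\mathcal F_\tau(qt)^{\rm vir}=\mathcal O_S(\partial S)\otimes\sum_{I\subset A_1}\sum_{H\subset A_0}(-1)^{|I|+|A_0\smallsetminus H|}\,\Delta_I^!\,K_I(qt+\psi_H)^{\rm vir}.$$

*With $q=0$ and without $\Gamma$, formula (c) holds for every type, in both cases (abs) and (deg).*

In (c), $\Gamma$ permutes the pairs $(I,H)$. The terms in one orbit are read as a single class induced from the stabilizer of one pair, after twisting by the sign of its action on $I\sqcup(A_0\smallsetminus H)$.

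## 3. Results used

Write $\mathsf M$ for a logarithmic structure and $\overline{\mathsf M}$ for its characteristic sheaf. For a section $m$ of $\overline{\mathsf M}^{\rm gp}$, let $\mathcal O(-m)$ be the line bundle of lifts of $m$. If $m$ lies in $\overline{\mathsf M}$, then $\mathcal O(m)$ has a canonical section, which vanishes exactly where $m\neq0$.

**(F1) Punctured maps** [ACGS2, §§2.1, 3.2, 5.1]. For our targets the definitions read as follows. A prestable punctured map to the Artin fan over an fs log scheme $U$ is a log curve $C/U$ with sections $\alpha_1,\dots,\alpha_r$ of $\overline{\mathsf M}_C^{\rm gp}$. These lie in $\overline{\mathsf M}_C$ away from the markings. At a marking write $\alpha_i=(x,u)\in\overline{\mathsf M}_U\oplus\mathbb Z$. If $u<0$, the canonical section of $\mathcal O(x)$ must be zero. In case (deg), $U$ lies over the log point and $\sum_{i\le k}\alpha_i=t$.

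At a marking with tangent line $T$, the bundle $\mathcal O(\alpha_i)$ restricts to $\mathcal O(x)\otimes T^{u}$. Punctured maps can be cut along nodes. Given a marking of the source by the graph of $\tau$, with the correct slopes, being $\tau$-marked is a strict closed condition.

**(F2) Charts** [ACGS2, §3.5]. A point of $\mathfrak M(\tau)$ of type $\omega$ has a smooth neighbourhood with a strict smooth map to the toric stratum
$$\operatorname{Spec}\mathbb C[Q_\omega\cap\tau^\perp]\subset\operatorname{Spec}\mathbb C[Q_\omega],$$
sending it to the torus-fixed point. In particular $\mathfrak M(\tau)$ is reduced. Similarly, the Artin stack $\mathfrak M\to B$ underlying $M$ is flat over $B$, with charts $\operatorname{Spec}\mathbb C[Q_\omega]$ along $\mathfrak M_0$. In case (deg) the charts can be chosen compatibly with the base parameter $t$.

Forgetting the marking by a type $\omega'$, modulo the relevant automorphisms of $\omega'$, is a finite map. In these charts it is the disjoint union of the orbit closures of the faces of type $\omega'$. The corresponding spaces of stable maps and their obstruction theories are obtained by base change.

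**(F3) Gluing** [ACGS2, Theorems B and C, §§4.2, 5.3]. The product of the strata of the relative Artin fan that correspond to the $D_{I_e}$ is open in
$$\mathcal S=(B\mathbb G_m)^{A_0}\times[\mathbb A^1/\mathbb G_m]^{A_1}.$$
In case (deg), the omitted line bundles are recovered from the trivialization of $\mathcal O(D_1+\dots+D_k)$ on $Y_0$. The smooth map $S\to\mathcal S$ is given by the bundles $L_{(e,i)}=\mathrm{pr}_e^*\mathcal O(D_i)$ and their sections $s_a$.

Put $\mathfrak M^{\rm ev}=\mathfrak M(\tau)\times_{\mathcal S}S$ and $\mathfrak N^{\rm ev}=\mathfrak N\times_{\mathcal S^2}S^2$. Cutting gives a finite map $\delta^{\rm ev}:\mathfrak M^{\rm ev}\to\mathfrak N^{\rm ev}$, and
$$M(\tau)=P\times_{\mathfrak N^{\rm ev}}\mathfrak M^{\rm ev}.$$
The perfect obstruction theory of $M(\tau)/\mathfrak M^{\rm ev}$ is pulled back from that of $P/\mathfrak N^{\rm ev}$. These are compatible with the obstruction theories over $\mathfrak M(\tau)$ and $\mathfrak N$.

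In the language of [Wi], both theories come from the same torsor: that of local extensions of the map with prescribed values at the cut nodes. This description uses no labels, so the statement also holds on quotients by $\operatorname{Aut}\tau$.

**(F4) Intersection theory.** We use Chow groups of Artin stacks [Kr, BS]. Virtual pullbacks are functorial and commute with proper pushforward and refined Gysin maps. This holds both in Chow groups [Ma] and in $G_0$ [Qu].

## 4. Compactifying the gluing

The cutting map $\mathfrak M(\tau)\to\mathfrak N$ need not be proper. We compactify it.

Let $T_e^\pm$ be the tangent lines at the two halves of $e$. Take the product of the log stacks $\mathfrak M(\tau_v)$, or their fs fibre product over the log point in case (deg). For each edge, add a free generator $\ell_e$ to the log structure, with $\mathcal O(\ell_e)=T_e^-\otimes T_e^+$ and zero section. Call the result $\mathfrak N'$. It is finite over $\mathfrak N$.

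In a product of charts (F2) at a point of type $\omega$, let $Q\subset\Xi_\omega$ be the monoid of elements that are nonnegative on $\sigma_\omega$. Then $\operatorname{Spec}\mathbb C[Q]$ consists of $|\Xi_\omega^{\rm tors}|$ copies of the toric variety of $\sigma_\omega$. The stack $\mathfrak N'_{\rm red}$ is locally smooth over the orbit closure of the face $\tau_0=\sigma_{(\tau_v)}$. By realizability, $\tau$ meets the relative interior of $\tau_0$. So this orbit closure is $\operatorname{Spec}\mathbb C[Q\cap\tau^\perp]$.

The $d_a$ are differences of global sections of $\overline{\mathsf M}_{\mathfrak N'}$. Subdividing along the hyperplanes $d_a=0$, for $a\in A$, therefore defines a logarithmic blowup of $\mathfrak N'$. Moreover
$$\tau=\tau_0\cap\{d_a=0:a\in A\}$$
is a cone of the subdivision. In case (deg) the omitted equations are redundant, because $\sum_{i\le k}d_{(e,i)}=t-t=0$.

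Let $Z$ be the reduced closed stratum of the cone $\tau$ in this blowup, and $\pi:Z\to\mathfrak N$ the resulting proper map. In a chart, $Z$ consists of copies of the toric variety whose fan is the subdivision of $\bar\sigma_\omega$ by the hyperplanes $d_a=0$. Let $Z^\circ\subset Z$ be the open substack where all $d_a$ vanish in $\overline{\mathsf M}^{\rm gp}$.

**Lemma 4.** *There is a canonical isomorphism of log stacks $Z^\circ\cong\mathfrak M(\tau)$, under which $\pi$ restricts to the cutting map.*

*Proof.* Let $\mathfrak G$ be the open substack of the whole blowup where all $d_a$ vanish. On fs log schemes it represents the subfunctor $\{d_a=0\}$ of $\mathfrak N'$.

A $U$-point of $\mathfrak N'$ consists of $\tau_v$-marked punctured maps from curves $C_v/U$, together with sections $\ell_e$ of $\overline{\mathsf M}_U$ having zero canonical section and isomorphisms $\mathcal O(\ell_e)\cong T_e^-\otimes T_e^+$. The latter data are equivalent to a gluing of the $C_v$ into a log curve $C/U$ with node parameters $\ell_e$.

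At the node $e$,
$$\overline{\mathsf M}^{\rm gp}_C=\{(x,y)\in(\overline{\mathsf M}_U^{\rm gp})^2:y-x\in\mathbb Z\ell_e\}.$$
So the sections $\alpha_i$ glue, with the given slopes, exactly when all $d_a$ vanish. By (F1), $\mathfrak G$ parametrizes punctured maps whose source is marked by the graph of $\tau$ and whose pieces are $\tau_v$-marked.

Thus $\mathfrak G$ and $\mathfrak M(\tau)$ are strict closed substacks of the stack of punctured maps with marked source and given slopes. They have the same geometric points, since a type contracts to $\tau$ exactly when its pieces contract to the $\tau_v$. As $\mathfrak M(\tau)$ is reduced, it equals $\mathfrak G_{\rm red}$.

In a chart, $\mathfrak G_{\rm red}$ is the union of the orbits of those faces $\gamma$ of $\sigma_\omega\cap\{d=0\}$ for which the smallest face $F$ of $\sigma_\omega$ containing $\gamma$ contains $\tau_0$. We have $\gamma=F\cap\{d=0\}$, and $\tau$ meets the interior of $\tau_0$. Hence the condition is equivalent to $\gamma\supset\tau$, and $\mathfrak G_{\rm red}=Z^\circ$. ∎

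**Monomial sheaves.** At each point of $Z$ or of $\mathfrak N'_{\rm red}$, the cone dual to $\overline{\mathsf M}$ contains $\tau$. Let $\varphi=qt+\psi_J$ with $q\in\mathbb Q$ and $J\subset A$, omitting $qt$ in case (abs).

Consider the $\mathcal O$-module generated by symbols $[m]$, where $m$ is a local section of $\mathsf M^{\rm gp}$ with $m\ge\varphi$ and with equality on $\tau$. The relations are $[nm]=n\cdot[m]$ for sections $n$ of $\mathsf M$ that are zero on $\tau$, acting through $\mathsf M\to\mathcal O$.

In a chart this is the monomial module with the basis described in §2.4. The description is compatible with localization. Indeed, an inequality holds on a face $n^\perp$ exactly when it holds on the whole cone after adding a large multiple of $n$. The basis is the set of lattice points of a rational polyhedron, and the coordinate ring is that of its recession cone, so the module is coherent.

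On $Z$ we call this sheaf $\mathcal F_Z(\varphi)$. Its restriction to $Z^\circ$ is $\mathcal F_\tau(\varphi)$. The pushforward to $\mathfrak N$ of the sheaf on $\mathfrak N'_{\rm red}$ is $\mathcal G(\varphi)$. On $Z$ each $\psi_a$ is a section of $\overline{\mathsf M}^{\rm gp}$, and
$$\mathcal F_Z(\varphi+\psi_a)=\mathcal F_Z(\varphi)\otimes\mathcal O(-\psi_a).\tag{2}$$

**Lemma 5.** $R\pi_*\mathcal F_Z(\varphi)=\mathcal G(\varphi)$.

*Proof.* By flat base change we may work in a toric chart. If no $m_0\in\Xi_\omega$ agrees with $\varphi$ on $\tau$, both sides vanish.

Otherwise $m_0-\varphi$ descends to a convex function on $\bar\sigma_\omega$ that is linear on each cone of the fan. It defines a nef $\mathbb Q$-divisor $\mathsf D$, and $\mathcal F_Z(\varphi)\cong\mathcal O(\lfloor\mathsf D\rfloor)$. The fan has convex support, so the higher cohomology is zero by Demazure vanishing for nef $\mathbb Q$-divisors [CLS, Theorem 9.3.5].

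The global sections are spanned by the monomials $m$ with $m=\varphi$ on $\tau$ and $m\ge\varphi$ on every cone containing $\tau$. These cones cover $\sigma_\omega$. ∎

## 5. Resolving the logarithmic diagonal

Let $\mathfrak B$ be the smooth stack parametrizing line bundles $L_a^\pm$ and line subbundles $R_a\subset L_a^-\oplus L_a^+$ for $a\in A$, together with sections $z_a$ of $R_a$ for $a\in A_1$. The two projections give a map $\mathfrak B\to\mathcal S^2$. The open substack $\mathfrak B^\circ$ where each $R_a$ is the graph of an isomorphism is isomorphic to $\mathcal S$.

Put $\widetilde S=\mathfrak B\times_{\mathcal S^2}S^2$. This is a smooth variety. Taking each $R_a$ to be the diagonal defines a closed embedding $\iota:S\to\widetilde S$, the logarithmic diagonal. Both $S$ and $\widetilde S$ are smooth over $\mathfrak B$.

### 5.1. The map $Z\to\mathfrak B$

Let $a=(e,i)$ and $u=u_{e,i}$. By (F1), the evaluation line bundles on $\mathfrak N$ are
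$$L_a^-=\mathcal O(x_a)\otimes(T_e^-)^{u},\qquad L_a^+=\mathcal O(y_a)\otimes(T_e^+)^{-u}.$$
Hence $L_a^+=L_a^-\otimes\mathcal O(d_a)$ on $Z$.

Put $\mu_a=\min(0,d_a)$. The canonical sections of $\mathcal O(-\mu_a)$ and $\mathcal O(d_a-\mu_a)$ have no common zero. They make $R_a=L_a^-\otimes\mathcal O(\mu_a)$ a subbundle of $L_a^-\oplus L_a^+$. For $a\in A_1$ we have $R_a=\mathcal O(\psi_a)$, and we let $z_a$ be its canonical section. This defines $Z\to\mathfrak B$ over $\mathcal S^2$. The preimage of $\mathfrak B^\circ$ is $Z^\circ$.

On $Z^\circ$, the subbundle $R_a$ is the graph of the isomorphism that glues $\mathcal O(\alpha_i)$ at the node. To see this, choose logarithmic coordinates $f_-f_+=\ell$ at the node. A lift of $\alpha_i$ has the form
$$m f_-^{u}=(m\ell^{u})f_+^{-u},$$
where $m$ lifts $x_a$ and $m\ell^u$ lifts $y_a$. Identifying these two generators is precisely the trivialization of $\mathcal O(d_a)$ given by $d_a=0$.

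Put $Z^{\rm ev}=Z\times_{\mathfrak B}\widetilde S=Z\times_{\mathfrak N}\mathfrak N^{\rm ev}$, with projection $g:Z^{\rm ev}\to\widetilde S$. We have shown that
$$g^{-1}(\iota S)=Z^\circ\times_{\mathcal S}S=\mathfrak M^{\rm ev},\tag{3}$$
and that the induced map to $\mathfrak N^{\rm ev}$ is $\delta^{\rm ev}$. Both $\mathfrak M^{\rm ev}$ and $Z^{\rm ev}$ are smooth over $Z$, and the embedding has the same codimension as $\iota$. Therefore $\iota^!$ sends the smooth pullback of any class on $Z$ to its smooth pullback on $\mathfrak M^{\rm ev}$.

### 5.2. The resolution

Let $W\subset\widetilde S$ be the preimage of the ordinary diagonal of $S$. Over the diagonal we have $L_a^-=L_a^+=L_a$. Let $w_a:R_a\to L_a$ be the difference of the two projections. The section $(s_a,s_a)$ lies in $R_a$ exactly when $s_aw_a=0$, so
$$W=\{s_aw_a=0:a\in A_1\}\subset S\times(\mathbb P^1)^A,\qquad \iota S=\{w_a=0:a\in A\}.$$
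For $I\subset A_1$ put
$$V_I=W\cap\{s_a=0:a\in I\}\cap\{w_a=0:a\in A_0\}.$$

**Lemma 6.** *We have $[\iota S]=\sum_I(-1)^{|I|}[V_I]$ as cycles on $W$. The signed restriction maps give an exact sequence*
$$0\to\iota_*\mathcal O_S(-\partial S)\to\mathcal O_{V_\varnothing}\to\bigoplus_{|I|=1}\mathcal O_{V_I}\to\bigoplus_{|I|=2}\mathcal O_{V_I}\to\cdots.$$

*Proof.* On $S\times(\mathbb P^1)^A$, the divisors $s_a=0$ $(a\in A_1)$ and $w_a=0$ $(a\in A)$ cross normally. For $J\subset A_1$, let $U_J$ be defined by $s_a=0$ for $a\in J$ and $w_a=0$ for $a\in A\smallsetminus J$. Then $[V_I]=\sum_{J\supset I}[U_J]$ and $U_\varnothing=\iota S$. Möbius inversion gives the first claim.

The complex starting at $\mathcal O_{V_\varnothing}$ is the tensor product of the sheaves $\mathcal O/(w_a)$ for $a\in A_0$ and the complexes
$$[\mathcal O/(s_aw_a)\to\mathcal O/(s_a)]\simeq\mathcal O(-S_a)/(w_a),\qquad a\in A_1.$$
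Étale locally the factors involve disjoint sets of coordinates, so this tensor product is also the derived one. This gives the second claim. ∎

Let $\widetilde S_I=\{z_a=0:a\in I\}$. It is smooth of dimension $2\dim S+|A_0|-|I|$, and it is the preimage of $S_I\times S_I$. The preimage of $\Delta_I$ in it is $W\cap\widetilde S_I$. By the equations above, this has dimension $\dim S+|A_0|$, hence the expected codimension $\dim S_I$. Thus
$$V_I\subset W\cap\widetilde S_I\subset\widetilde S_I\subset\widetilde S$$
is a chain of regular embeddings. Its refined Gysin map is
$$w^!\,\Delta_I^!\,z_I^!,\tag{4}$$
where $z_I=(z_a)_{a\in I}$ and $w=(w_a)_{a\in A_0}$. On $g^{-1}W$, the section $w$ takes values in $\bigoplus_{a\in A_0}\mathcal O(-\psi_a)$.

### 5.3. Proof of Theorem 3(c)

A coherent sheaf on $W$ is a perfect complex on $\widetilde S$ supported on $W$. Derived tensor product with its pullback defines a map $G_0(Z^{\rm ev})\to G_0(g^{-1}W)$, additive in the sheaf. For the structure sheaf of a regularly embedded subscheme, this is the refined Gysin map followed by pushforward.

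Apply Lemma 6 in this way to the pullback of $\mathcal F_Z(qt+\psi_{A_0})$. Since $\psi_{A_0}=0$ on $Z^\circ$, equation (3) shows that the first term gives $\mathcal O_S(-\partial S)\otimes\mathcal F_\tau(qt)$ on $\mathfrak M^{\rm ev}$.

For the other terms use (4). After pushforward, $w^!$ is multiplication by
$$\sum_{H'\subset A_0}(-1)^{|H'|}\mathcal O(\psi_{H'}).$$
Put $H=A_0\smallsetminus H'$ and use (2). Suppressing smooth pullbacks, we obtain in $G_0(g^{-1}W)$
$$\mathcal O_S(-\partial S)\otimes\mathcal F_\tau(qt)=\sum_{I,H}(-1)^{|I|+|A_0\smallsetminus H|}\,\Delta_I^!\,z_I^!\,\mathcal F_Z(qt+\psi_H).\tag{5}$$

The class $z_I^!\mathcal F_Z(\varphi)$ is that of the Koszul complex with terms $\mathcal F_Z(\varphi+\psi_J)$ for $J\subset I$. This complex is exact off $\pi^{-1}\mathfrak N_I$. By Lemma 5 its derived pushforward is $K_I(\varphi)$. Hence $K_I(\varphi)$ is exact off $\mathfrak N_I$, and the hypercohomology spectral sequence gives
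$$\pi_*z_I^!\mathcal F_Z(\varphi)=[K_I(\varphi)]\in G_0(\mathfrak N_I).$$

Push (5) forward to $\mathfrak N^{\rm ev}\times_{S^2}S$ and apply virtual pullback. By (F3) and (F4), the result is formula (c).

Nothing so far used boundedness. If $\tau$ is bounded, $\Gamma$ preserves the edge orientations and the sets $A_0,A_1$. It therefore acts on every construction above, and the argument takes place on the quotient stacks. The summand $\mathcal O_{V_I}$ in Lemma 6 carries the character $\det\mathbb C^I$. The summand indexed by $H'$ in the Koszul complex of $w$ carries $\det\mathbb C^{H'}$. These are the stated signs. ∎

### 5.4. The same argument for cycles

Since $\widetilde S$ is smooth, cycles on $W$ can be intersected with $[Z^{\rm ev}]$ using the graph of $g$ [Fu, §8.1]. This operation is linear in the cycle. For a regularly embedded subscheme it is the refined Gysin map. Applying it to the cycle identity of Lemma 6, and using (3), (4), (F3) and (F4), gives
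$$\delta_*[M(\tau)]^{\rm vir}=\sum_{I\subset A_1}(-1)^{|I|}\Delta_I^!\,\Theta_I^{\rm vir},\tag{6}$$
where
$$\Theta_I=\pi_*\Big(\prod_{a\in A_0}c_1(\mathcal O(-\psi_a))\cap z_I^![Z]\Big)\in A_*(\mathfrak N_I).$$

## 6. Proof of Theorem 1

We evaluate (6) by degenerating $Z$.

**Step 1: genericity.** Consider the equations
$$d_a=\nu_a\ \ (a\in A_0),\qquad x_a=\xi_a,\quad y_a=\eta_a,\quad d_a=\eta_a-\xi_a\ \ (a\in A_1).\tag{7}$$
Take any subsystem with at most two equations for each $a\in A_1$. Its right sides are linearly independent over $\mathbb Q$, and its left sides are rational forms. Hence:

> **(G)** If such a subsystem has a solution in the span of $\bar\sigma_\omega$, its linear forms are independent on that span.

Suppose $p\in\bar\sigma_\omega$ solves such a subsystem of $\dim\bar\sigma_\omega$ equations. By (G), it is the unique solution and solves no larger subsystem. It also lies in no proper face, since the faces are cones $\bar\sigma_{\omega'}$ of smaller dimension.

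It follows that $c_I(\omega)$ is well defined, and that it is unchanged by small perturbations of the parameters. The same stability holds for (G). Both are also unchanged by positive scaling.

Only finitely many $\omega$ occur in $\mathfrak N$. We may therefore perturb and scale so that the parameters are integers, and so that all vertices of the subdivisions in Step 2 are lattice points.

**Step 2: the degeneration.** Give $\mathbb A^1$ its toric log structure, with generator $h$. Multiply the right sides of (7) by $h$, and subdivide $Z\times\mathbb A^1$ along the resulting hyperplanes. This gives a proper map $\widehat Z\to Z\times\mathbb A^1$ that is an isomorphism over $\mathbb G_m$.

In a chart, the components of the fibre $\widehat Z_0$ correspond to the vertices $p$ of the subdivision of $\bar\sigma_\omega$ by the hyperplanes (7) and $d_a=0$. They have multiplicity one, because the vertices are integral.

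On $\widehat Z$ we have the following sections of $\overline{\mathsf M}^{\rm gp}$:
$$\hat\psi_a=\min(0,\,d_a-\nu_ah)\quad(a\in A_0),$$
$$\hat\psi_a=\max\big(0,\ \min(x_a-\xi_ah,\ y_a-\eta_ah)\big)\quad(a\in A_1).$$
They restrict to $\psi_a$ over $1\in\mathbb A^1$.

For $a\in A_1$ we have $0\le\hat\psi_a\le\min(x_a,y_a)$. So the canonical section $\hat z_a$ of $\mathcal O(\hat\psi_a)$ vanishes only over $\mathfrak N_{\{a\}}$. The definition of $\Theta_I$ therefore extends to a class on $\mathfrak N_I\times\mathbb A^1$. Its restrictions to $0$ and $1$ agree, so
$$\Theta_I=\sum_F\pi_*\Big(\prod_{a\in A_0}c_1(\mathcal O(-\hat\psi_a))\cap\hat z_I^![F]\Big),\tag{8}$$
where $F$ runs over the irreducible components of $\widehat Z_0$.

**Step 3: one component.** Fix $F$. Its image $\pi(F)$ is a component of the closed stratum of some type $\omega$. In a chart at a general point of $\pi(F)$, each branch of $F$ comes from a vertex $p$ in the relative interior of $\bar\sigma_\omega$. Put $n=\dim\bar\sigma_\omega$. Then $\dim F=\dim\pi(F)+n$.

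The values at $p$ of the forms in (7) are orders of vanishing along $F$, so they depend only on $F$. Classify the indices as follows.

- An index $a\in A_0$ is *active* if $d_a(p)=\nu_a$.
- An index $a\in A_1$ is *active* if $(x_a(p),y_a(p))$ lies on the tripod. It is *outer* if this point lies outside the quadrant, and *inner* in the remaining case.

By (G) there are at most $n$ active indices. If there are exactly $n$, none of them lies at the apex of its tripod.

Strict inequalities at $p$ determine the corresponding minima and maxima on every cone containing $(p,1)$. Also $\mathcal O(h)$ is trivial. So the non-active indices behave as follows along $F$.

- If $a$ is outer, then $\hat\psi_a=0$ and $\hat z_a$ is invertible.
- If $a$ is inner, then $\mathcal O(\hat\psi_a)$ is $L_a^-$ or $L_a^+$.
- If $a\in A_0$ is not active, then $\mathcal O(\hat\psi_a)$ is $\mathcal O$ or $L_a^+\otimes(L_a^-)^{-1}$.

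Now consider the contribution of $(F,I)$ to (6), through (8). It is zero if $I$ contains an outer index. Otherwise $x_a(p)$ and $y_a(p)$ are positive for $a\in I$. Then all of $F$ maps to $\mathfrak N_I$, and we may replace $\hat z_I^!$ by $\prod_{a\in I}c_1(\mathcal O(\hat\psi_a))$.

The non-active factors are pulled back from $\mathfrak N$, so they come out of $\pi_*$. This has two consequences.

1. If some $a\in A_0$ is not active, the contribution is zero, because $L_a^+\cong L_a^-$ on $P_\Delta$.
2. If $A_0\cup I$ contains fewer than $n$ active indices, the contribution is zero. Indeed, the product of the active factors with $[F]$ then has dimension greater than $\dim\pi(F)$.

We may therefore assume that there are exactly $n$ active indices, forming a set $A_0\cup I_F$. We may also assume that $I=I_F\sqcup J$, where $J$ is a set of inner indices.

**Step 4: inner indices cancel.** Put
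$$\theta_F=\pi_*\Big(\prod_{a\in A_0}c_1(\mathcal O(-\hat\psi_a))\prod_{a\in I_F}c_1(\mathcal O(\hat\psi_a))\cap[F]\Big).$$
This is a multiple of $[\pi(F)]$. The class $\theta_F^{\rm vir}$ lives over $S_{I_F\cup J}\times S_{I_F\cup J}$ for every set $J$ of inner indices.

The normal bundle of $S_{I_F\cup J}$ in $S_{I_F}$ is $\bigoplus_{a\in J}L_a$. By the excess intersection formula [Fu, Theorem 6.3], the contribution of $(F,I_F\sqcup J)$ is
$$(-1)^{|I_F|+|J|}\prod_{a\in J}c_1(L_a)\cap\Delta^!_{I_F\cup J}\,\theta_F^{\rm vir}=(-1)^{|I_F|+|J|}\,\Delta^!_{I_F}\theta_F^{\rm vir}.$$
The sum over $J$ vanishes unless there are no inner indices.

The surviving vertices $p$ are thus exactly the points counted by $c_{I_F}(\omega)$. Every such point does occur as a vertex, since it is the intersection of $n$ independent hyperplanes from (7).

**Step 5: multiplicities.** Fix such a point $p$. Over a general point of the stratum of type $\omega$, the corresponding part of $\widehat Z_0$ consists of $|\Lambda_\omega^{\rm tors}|$ complete toric varieties of dimension $n$. Their character lattice is $\Lambda_\omega/\mathrm{tors}$, because $p$ is integral.

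For each active $a$, the character $\lambda_a$ extends to a morphism from each of these varieties to $\mathbb P^1$. Near $p$, and up to a linear function, the relevant function is $\pm\max(0,\lambda_a-\lambda_a(p)h)$. So the line bundle occurring in $\theta_F$ is the pullback of $\mathcal O(\pm1)$. The sign is $+$ for $a\in A_0$ and on the horizontal and vertical rays. It is $-$ on the diagonal ray.

The total degree of the map from these varieties to $(\mathbb P^1)^n$ is $[\Lambda_\omega:\langle\lambda_a\rangle]$. The additional factor $(-1)^{|I_F|}$ turns the product of the signs into $\operatorname{sign}(p)$. Summing over $F$ gives
$$\delta_*[M(\tau)]^{\rm vir}=\sum_{I,\omega}c_I(\omega)\,\Delta_I^![\overline{\mathfrak N}_\omega]^{\rm vir},$$
where $\overline{\mathfrak N}_\omega$ is the reduced closed stratum of type $\omega$. By (F2),
$$[\overline{\mathfrak N}_\omega]^{\rm vir}=\frac1{|\operatorname{Aut}\omega|}\,j_{\omega*}\prod_v[M(\omega_v)]^{\rm vir}.$$
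This proves Theorem 1. ∎

## 7. Proof of Theorem 2

Temporarily allow the vertices of a diagram to carry arbitrary types. Then $[M(\tau)]^{\rm vir}$ gives the class of a diagram with no edges. By (1), it suffices to treat such classes.

Suppose the type at some vertex has an edge, and apply Theorem 1 to it. The evaluations at its legs and its underlying stable map both factor through $P_\Delta$. The Gysin maps already present commute with proper pushforward and with the new Gysin maps. The class of the diagram therefore becomes a finite combination of classes of diagrams with strictly more edges.

Discard the terms with empty moduli spaces. Suppose the genus is $g$, there are $N$ markings, and the degree against a fixed ample line bundle is $d$. In a remaining term, stability gives $2g_v-2+\operatorname{val}(v)+3d_v\ge1$ at each vertex. Summing over the vertices shows that there are at most $2g-2+N+3d$ of them. The first Betti number is at most $g$, so the number of edges is bounded. The process therefore stops, and it stops only when every type has one vertex.

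For the numerical statement, deformation invariance moves the integral from $M_b$ to $M_0$. The evaluation and cotangent line classes are pulled back from $\overline{\mathcal M}$. Finally, insert the Künneth decomposition of the diagonal of each smooth projective variety $D_{J_e}$. The integral over each diagram becomes a finite sum of products of vertex integrals. ∎

## 8. Proof of Theorem 3(a) and (b)

By definition, $\mathcal O^{\rm vir}_M=(\mathcal O_{\mathfrak M})^{\rm vir}$, and similarly on each fibre. Since $\mathfrak M$ is flat over $B$, (F4) gives $b^!\mathcal O_M^{\rm vir}=\mathcal O_{M_b}^{\rm vir}$. The Euler characteristic in (a) is therefore the generic rank of the pushforward of $V\otimes\mathcal O_M^{\rm vir}$ to $B$. This proves (a).

For (b), work in a chart $\operatorname{Spec}\mathbb C[Q_\omega]$ of $\mathfrak M$ at a point of $\mathfrak M_0$. Put
$$\Pi=\omega\cap\{t=1\},\qquad\operatorname{ord}(m)=\min_\Pi m\quad(m\in Q_\omega).$$
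Choose $N$ such that $\operatorname{ord}$ takes values in $\frac1N\mathbb Z$ in all charts. Let $\mathcal I_q$ be the ideal spanned by the monomials with $\operatorname{ord}(m)\ge q$, or equivalently $m\ge qt$ on $\omega$. As in §4, these ideals are intrinsic and glue over $\mathfrak M$.

We have $\mathcal I_0=\mathcal O$. Since $Q_\omega$ is saturated, $\mathcal I_1$ is generated by the monomial $t$, so it is the ideal of $\mathfrak M_0$. Thus
$$[\mathcal O_{\mathfrak M_0}]=\sum_{q\in[0,1)\cap\frac1N\mathbb Z}[\mathcal I_q/\mathcal I_{q+1/N}].\tag{9}$$

Consider the complex
$$0\to\mathcal I_q/\mathcal I_{q+1/N}\to\bigoplus_{\dim\tau=1}\mathcal F_\tau(qt)\to\bigoplus_{\dim\tau=2}\mathrm{or}_\tau\otimes\mathcal F_\tau(qt)\to\cdots,\tag{10}$$
where $\tau$ runs over the bounded faces of $\omega$. Each differential sends a monomial $m$ to itself, with the cellular incidence sign, on the faces where $m=qt$. It sends $m$ to zero on the other faces. These maps are $\mathbb C[Q_\omega]$-linear.

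We check exactness one monomial at a time. The part of degree $m$ vanishes unless $m\in Q_\omega$ and $\operatorname{ord}(m)=q$. In that case it is the augmented cellular cochain complex of the union of the compact faces of $\Pi\cap\{m=q\}$. This is a nonempty polyhedron containing no line. Such a polyhedron deformation retracts onto the union of its compact faces, so that union is contractible. Hence (10) is exact.

The complex (10) is intrinsic, so it glues over $\mathfrak M_0$. By (F2), its terms are the pushforwards of $\mathrm{or}_\tau\otimes\mathcal F_\tau(qt)$ from the stacks $[\mathfrak M(\tau)/\operatorname{Aut}\tau]$, for bounded types $\tau$.

Finally, $\mathcal F_\tau(qt)$ vanishes unless $qt$ is integral on $\tau$, that is, unless $q\in\frac1{m_\tau}\mathbb Z$. Substituting (10) into (9) and applying virtual pullback proves (b). ∎
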